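\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Negatively curved Finsler models\\ of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
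\maketitle

\begin{abstract}
We prove that every torsion-free Gromov hyperbolic group is the fundamental group of a compact smooth Finsler manifold with strictly convex boundary and negative flag curvature. The metric is not required to be reversible. The corresponding statements for Riemannian manifolds and for $\CAT(0)$-spaces are known to be false. We first construct a negatively curved Finsler metric near a convex subset of an infinite-dimensional projective space, and then reduce the dimension.
\end{abstract}

\section{Introduction}

Ohta \cite{Oh} extended several results on barycenters from $\CAT(0)$-spaces to Gromov hyperbolic spaces, up to errors depending on the hyperbolicity constant $\delta$. One of his motivations was that Gromov hyperbolic spaces include non-Riemannian Finsler manifolds. The errors are unavoidable, because $\delta$-hyperbolicity says nothing about scales below $\delta$. This raises a more basic question. Can one replace a hyperbolic space, without losing its symmetries, by a space that is negatively curved at every scale?

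For groups, this is Gromov's realization problem \cite{Gr1}, \cite[p.~193]{Gr2}. It asks whether every hyperbolic group acts properly and cocompactly on a $\CAT(-1)$-space, or at least on a $\CAT(0)$-space. The answer was recently found to be negative \cite{OA1}, even for torsion-free groups. In particular, some torsion-free hyperbolic group is not the fundamental group of any compact negatively curved Riemannian manifold with convex boundary.

We show that the answer becomes positive, in the smooth and finite-dimensional category, once Finsler metrics are allowed (Theorem~\ref{th:main}):
\begin{quote}\emph{Every torsion-free hyperbolic group is the fundamental group of a compact smooth Finsler manifold with strictly convex boundary and negative flag curvature.}\end{quote}
Thus the Finsler manifolds that motivated \cite{Oh} provide models for all torsion-free hyperbolic groups. As is customary in Finsler geometry, we do not require $F(-v)=F(v)$. Our construction uses this freedom, and it gives no useful bound on the dimension.

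Let us compare this with earlier models valid for all hyperbolic groups. Mineyev and Yu \cite{MY} constructed strongly bolic metrics, and Nica and \v Spakula \cite{NS} showed that Green metrics are strongly hyperbolic. These are metrics on the group itself. Lang \cite{La} and Descombes and Lang \cite{DL} obtained actions on injective polyhedral complexes with a convex geodesic bicombing; such spaces are in general singular and not uniquely geodesic. For groups with suitable Anosov representations, there are convex cocompact actions on Hilbert geometries \cite{DGK2} and smooth Axiom~A flows \cite{DMS}. Those constructions require a linear representation of finite dimension, whereas hyperbolic groups need not even be residually finite \cite{OA2}.

The proof has three stages. First, by counting weighted quasi-geodesics, we construct a representation on a Hilbert space that preserves an indefinite bilinear form and expands in essentially one direction. The model case is the embedding of a tree into infinite-dimensional hyperbolic space \cite{BIM}. The idea of building Hilbert spaces by cutting along geodesics comes from Lafforgue \cite{Laf} and Ozawa \cite{Oz}, and the resulting picture resembles the pseudo-Riemannian one of \cite{DGK1}. Second, we consider a Funk-type metric on the projectivization. Its geodesics are straight lines, but it need not be smooth in the directions of the limit set. We smooth it by averaging Hamiltonians over a long range of scales, which keeps the curvature negative. Third, we restrict the metric to a finite-dimensional submanifold. This may create positive curvature in directions transverse to a thin convex set, which we remove by a small perturbation. This last step is in the spirit of Anderson's metrics on vector bundles \cite{An}.

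Section~\ref{sc:pre} collects preliminaries. The representation is constructed in Section~\ref{sc:lin}, and its convex geometry is studied in Section~\ref{sc:core}. We then construct the metric, the thin convex domains, and the finite-dimensional manifold in Sections~\ref{sc:inf}, \ref{sc:thin}, and \ref{sc:fin}, respectively.

\section{Preliminaries}\label{sc:pre}

We write $c,C$ for positive constants that may change from line to line, $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

\subsection{Hyperbolic groups}

Let $\Gamma$ be a non-elementary hyperbolic group. By \cite[Theorem~6.1]{NS} (see also \cite[\S 2]{Ni}), $\Gamma$ has a left-invariant, roughly geodesic metric $d$, quasi-isometric to a word metric, for which
\[ \rho_y(x,z):=e^{-(x|z)_y},\qquad (x|z)_y:=\tfrac12\{d(y,x)+d(y,z)-d(x,z)\}, \]
satisfies
\begin{equation}\label{eq:rho}
\rho_y(x,z)\le\rho_y(x,w)+\rho_y(w,z),\qquad \rho_w(y,o)\rho_y(w,o)=e^{-d(y,w)}.
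\end{equation}
The inequality is the cited theorem, and the identity holds in any metric space.

For a small $\kappa>0$, define the \emph{tube} $W(o,p):=\{y\in\Gamma\mid\rho_y(o,p)\ge\kappa\}$. It lies in a uniformly bounded neighborhood of any rough geodesic from $o$ to $p$. We fix $\kappa$ so small that the following hold.
\begin{itemize}
\item Any $o,p$ are joined by a rough geodesic, with uniform constant, on which $\rho_y(o,p)\ge8\kappa$.
\item Any four points can be labelled $x_1,\dots,x_4$ so that there are $y,y'$ with $y\in W(x_1,x_2)\cap W(x_i,y')$ and $y'\in W(x_3,x_4)\cap W(x_i,x_j)$ for $i=1,2$ and $j=3,4$.
\end{itemize}
The second property follows from the approximation of four points by a tree \cite{Gr1}.

\subsection{Finsler metrics}

We refer to \cite{BCS,CS} for Finsler geometry. A \emph{Finsler metric} is a positively homogeneous function $F(y,v)$ on the tangent bundle, smooth and positive for $v\ne0$, such that $\sL:=F^2/2$ has positive-definite Hessian in $v$. On a Hilbert manifold, we require this Hessian to define the topology of the tangent space.

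In a chart, put $\sa=\sL_{vv}$, $\sbb=\sL_{vy}$ and $\scc=\sL_{yy}$. Geodesics solve $\sa\ddot y=\sL_y-\sbb\dot y$. The second variation of energy along a geodesic is the integral of $\langle\sa\dot w,\dot w\rangle+2\langle\sbb w,\dot w\rangle+\langle\scc w,w\rangle$. Put $Dw:=\dot w+\frac12\sa^{-1}(\dot\sa+\sbb-\sbb^*)w$. After integration by parts, the integrand becomes $\langle\sa Dw,Dw\rangle-\cR(w,w)$, where
\begin{equation}\label{eq:R}
\cR(w,w)=\big\langle(-\scc+\dot\sbb-\tfrac12\ddot\sa)w,w\big\rangle
+\tfrac14\big\langle\sa^{-1}(\dot\sa+\sbb-\sbb^*)w,(\dot\sa+\sbb-\sbb^*)w\big\rangle.
\end{equation}
This is the unique such expression with $D$ compatible with $\sa$, so it is the usual index form. Hence the \emph{flag curvature} at $v=\dot y$ is
\[ \mathbf K(v,w)=\frac{\cR(w,w)}{F^2(v)\langle\sa w,w\rangle-\langle\sa v,w\rangle^2}. \]
Formula \eqref{eq:R} involves at most two $y$-derivatives of $\sL$, and the first three derivatives of the geodesic.

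If $F$ satisfies Hamel's equation $F_y=F_{vy}v$, then its geodesics are straight lines. At a point where $F_y(v)=0$ we then have (see \cite{CS})
\begin{equation}\label{eq:proj}
\mathbf K(v,w)=-F_{yy}(v,v)/(2F^3).
\end{equation}
A regular sublevel set $\{f\le t\}$ has \emph{strictly convex boundary} if $(f\circ\gamma)''(0)>0$ for every geodesic $\gamma$ tangent to $\{f=t\}$ at time $0$.

\subsection{Smoothing intersections of convex sets}

For a large number $m$, let $\varphi(t):=e^{m-m/t}$ for $t>0$ and $\varphi(t):=0$ for $t\le0$. Then $\varphi(t)\le1$ if and only if $t\le1$, and for such $t$ we have $\varphi'\ge\varphi$ and $\varphi''\ge(m-2)\varphi'$.

\begin{lemma}[Convexification]\label{lm:conv}
On an affine hyperplane in a Hilbert space, consider finitely many functions $q_i=\psi_i\circ\pi_i$, where $\pi_i(y)=T_iy/l_i(y)$ with $T_i,l_i$ linear. Suppose that, at a point $y$,
\[ d^2\psi_i\ge c|\cdot|^2,\quad |d\pi_i(v)|\ge c|v|,\quad |l_i(v)/l_i(y)|\le C|v|,\quad q_i\le A+1. \]
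If $m$ is large in terms of $c$ and $C$, then $f:=\sum_i\varphi(q_i-A)$ satisfies $d^2f(v,v)\ge\frac12c^3f(y)|v|^2$.
\end{lemma}

\begin{proof}
We have $d^2\pi_i(v,v)=-2(l_i(v)/l_i(y))\,d\pi_i(v)$, and hence $d^2q_i(v,v)\ge c^3|v|^2-2C|v||dq_i(v)|$. The last term is absorbed by $\varphi''\,dq_i(v)^2$, at the cost of half of the first.
\end{proof}

\section{A linear model}\label{sc:lin}

Suppose that $\Gamma$ acts by bounded operators on a Hilbert space $V$, preserving a symmetric bilinear form $B$, and let $u_1\in V$. We write
\[ u_x:=xu_1,\quad \ell_x:=B(u_x,\cdot),\quad K(x,z):=B(u_x,u_z),\quad \|Y\|_x:=\|x^{-1}Y\|. \]
The dual norm on $V^*$ is also denoted by $\|\cdot\|_x$. Let $\cC$ be the closed convex cone generated by the $u_x$.

\begin{proposition}[Linear model]\label{pr:lin}
There are such data, with $V$ separable and infinite-dimensional and $B$ bounded, having the following properties.
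\begin{enumerate}[\rm(i)]
\item $K(o,p)\ge\frac12e^{cd(o,p)}$, and $\frac12\le K(o,y)K(y,p)/K(o,p)\le2$ for $y\in W(o,p)$.
\item For $Y,Y'\in\cC$ and $x,z\in\Gamma$,
\[ K(x,z)B(Y,Y)\le3\ell_x(Y)\ell_z(Y),\qquad B(Y,Y')^2\ge0.99\,B(Y,Y)B(Y',Y'). \]
\item For $Y\in V$, $P\in V^*$ and $o,p\in\Gamma$,
\begin{align*}
\|Y\|_p^2+\sum_{y\in W(o,p)}\ell_y(Y)^2&\lesssim\|Y\|_o^2+\ell_p(Y)^2,\\
\|P\|_p^2+\sum_{y\in W(o,p)}P(u_y)^2&\lesssim\|P\|_o^2+P(u_p)^2.
\end{align*}
\end{enumerate}
\end{proposition}

The construction depends on a large parameter $L$. Until $L$ is fixed, $o(1)$ refers to $L\to\infty$ and is uniform in all points, and constants depending on $L$ are written $C_L$.

\subsection{Weighted paths}

Put
\[ b(x,y,z):=\max\{\rho_y(x,z)-4\kappa,0\},\qquad \tau(x,z):=\sum_yb(x,y,z)\asymp1+d(x,z). \]
A \emph{step} is an ordered pair $(x,y)$ with $\sqrt L\le\tau(x,y)\le L^2$. Set $a(x,y):=e^{-\tau(x,y)/L}$ for steps and $a(x,y):=0$ otherwise. A step $(y,w)$ is a \emph{successor} of $(x,y)$ if $b(x,y,w)>0$. A \emph{path} is a sequence $y_0,\dots,y_k$, $k\ge1$, whose consecutive pairs are steps, each a successor of the previous one. Its weight is
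\[ (2/L)^{k-1}\prod_{i=1}^ka(y_{i-1},y_i)\prod_{i=1}^{k-1}b(y_{i-1},y_i,y_{i+1}). \]
We define the symmetric invariant kernel
\[ K(x,z):=\one_{\{\tau(x,z)<\sqrt L\}}+(\text{total weight of the paths from $x$ to $z$}). \]
A step $(x,y)$ is \emph{$o$-outgoing} if $\rho_y(x,o)\le2\kappa$, and \emph{$o$-incoming} otherwise.

Given $o\ne p$, order $W=W(o,p)$ so that $o$ is first, $p$ is last, and $d(o,\cdot)$ is nondecreasing up to a uniformly bounded error. The reverse order has the same properties for $(p,o)$. Put $m(y):=b(o,y,p)$ and $t_y:=L^{-1}\sum_{w<y}m(w)$. For $y,w\in W$ and any interval $I$,
\begin{equation}\label{eq:tau}
\tau(y,w)=L|t_y-t_w|+O(1),\qquad\#\{w\in W\mid t_w\in I\}\lesssim1+L|I|.
\end{equation}
Indeed, let $w<y$. If $v$ lies near the rough geodesic, between $w$ and $y$ and at distance at least $i$ from both, then $|b(w,v,y)-m(v)|\le\rho_v(w,o)+\rho_v(y,p)\lesssim e^{-i}$. Also $b(w,v,y)=0$ for $v$ far from this segment. The second assertion holds because $m\ge4\kappa$ along a rough geodesic.

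\begin{lemma}[Steps]\label{lm:step}
With $\epsilon_L:=Ce^{-c\sqrt L}$, the following hold for large $L$.
\begin{enumerate}[\rm(a)]
\item If $\rho_y(x,o)\le3\kappa$, then every successor $(y,w)$ of the step $(x,y)$ has $\rho_w(y,o)\le\epsilon_L$.
\item If $(y,w)$ is $o$-incoming, then $\rho_y(w,o)\le\epsilon_L$ and $d(o,w)\le d(o,y)-c\sqrt L$. If moreover $y\in W$, then $\rho_w(y,p)\le\epsilon_L$, $w\in W$ and $w<y$.
\item If $w<y$ in $W$, $m(w)>0$, and $(y,w)$ is a step, then it is $o$-incoming.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{eq:rho} repeatedly. In (a), we have $\rho_y(w,o)\ge\kappa$, so $\rho_w(y,o)\le e^{-d(y,w)}/\kappa$. The first two claims of (b) follow in the same way from $\rho_w(y,o)>2\kappa$. If $y\in W$, then $\rho_y(w,p)\ge\kappa/2$. Hence $\rho_w(y,p)\le\epsilon_L$ and $\rho_w(o,p)\ge2\kappa-\epsilon_L$. In (c), we have $\rho_w(y,p)\lesssim e^{-d(y,w)}$, so $\rho_w(y,o)\ge4\kappa-\epsilon_L$.
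\end{proof}

By (a), a path that has become $o$-outgoing stays so. The last step of a path ending at $o$ is $o$-incoming, and therefore all its steps are. By (b), the sum defining $K$ is finite.

For a finitely supported $\mu:\Gamma\to\R$ and a step $(x,y)$, let $a(x,y)\hat\mu(x,y)$ be the sum, over all paths starting with $(x,y)$, of the weight times the value of $\mu$ at the endpoint. Then
\begin{align}
\hat\mu(x,y)&=\mu(y)+\frac2L\sum_wb(x,y,w)a(y,w)\hat\mu(y,w),\label{eq:rec}\\
\ell_x(\mu):=\sum_zK(x,z)\mu(z)&=\sum_{\tau(x,z)<\sqrt L}\mu(z)+\sum_wa(x,w)\hat\mu(x,w).\nonumber
\end{align}
Define
\[ \|\mu\|_o^2:=\sum_y\mu(y)^2+\sum_{(x,y)\ o\text{-outgoing}}\hat\mu(x,y)^2. \]
Define $\|\mu\|_{o,p}$ in the same way, but using only the steps that are both $o$-outgoing and $p$-outgoing. Note that $\|\delta_o\|_o=1$ for the Dirac mass $\delta_o$.

Along a tube, \eqref{eq:rec} is close to a one-dimensional Volterra equation. For $y\in W$, put
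\[ g(y):=\sum_wa(y,w)\hat\mu(y,w),\qquad\bar g(y):=\sum_wa(y,w)|\hat\mu(y,w)|, \]
summing only over $o$-incoming steps $(y,w)$. If $(y,w)$ and $(w,w')$ are both $o$-incoming, then $|b(y,w,w')-m(w)|\le2\epsilon_L$ by Lemma~\ref{lm:step}(b). Hence, for $y\in W$ and $(y,w)$ $o$-incoming,
\begin{equation}\label{eq:in}
\hat\mu(y,w)=e(y,w)+\frac2L\big\{m(w)g(w)+O(\epsilon_L)\bar g(w)\big\}.
\end{equation}
Here $e(y,w)$ consists of $\mu(w)$ and the terms of \eqref{eq:rec} coming from $o$-outgoing successors. These successors are also $p$-outgoing, by Lemma~\ref{lm:step}(a),(b). Put
\[ I_g(y):=\frac2L\sum_{w<y}e^{-(t_y-t_w)}m(w)g(w). \]
By \eqref{eq:tau}, a pair $w<y$ is a step unless $t_y-t_w\le2L^{-1/2}$ or $t_y-t_w\ge L/2$. Summing \eqref{eq:in} and using Lemma~\ref{lm:step}(c), we obtain
\begin{equation}\label{eq:Vol}
\Big|g(y)-I_g(y)-\sum_wa(y,w)e(y,w)\Big|\le\sum_{w<y}E(y,w)\bar g(w),
\end{equation}
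where the matrix $E\ge0$ has entries $O(1/L)$, and row and column sums $o(1)$. Finally, if $y^+$ is the next point of $W$ and $h_y:=m(y)/L=t_{y^+}-t_y$, then
\begin{equation}\label{eq:ode}
I_g(y^+)=e^{-h_y}\{I_g(y)+2h_yg(y)\}.
\end{equation}

\subsection{Estimates along a tube}

\begin{lemma}[Multiplicativity]\label{lm:mult}
We have $K(o,p)\ge(1-o(1))e^{cd(o,p)/L}$, and $K(o,p)=(1+o(1))K(o,y)K(y,p)$ for $y\in W(o,p)$.
\end{lemma}

\begin{proof}
The case $o=p$ is trivial. Take $\mu=\delta_o$. Then $\hat\mu$ vanishes on $o$-outgoing steps, $e(y,w)=\delta_o(w)$, and $g(y)=\bar g(y)=K(y,o)-\one_{\{\tau(y,o)<\sqrt L\}}$. Put $J(y):=e^{-t_y}+I_{K(\cdot,o)}(y)$. Then $J(o)=K(o,o)=1$, and \eqref{eq:Vol} gives
\[ K(y,o)=J(y)+o(1)\max_{w<y}K(w,o). \]
Moreover $J(y^+)=e^{-h_y}\{J(y)+2h_yK(y,o)\}$. By induction along $W$, we get $K(y,o)=(1+o(1))J(y)$ and $J(y^+)\ge e^{h_y/2}J(y)$. This proves the lower bound, and shows that $K(w,o)\le2K(y,o)$ for $w<y$.

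Let $y\ne o$, and put
\[ \omega(w):=\delta_o(w)+\frac2Lm(w)K(w,o),\qquad\omega'(v):=\delta_p(v)+\frac2Lm(v)K(v,p). \]
What we have proved, applied in both directions, yields
\begin{equation}\label{eq:prod}
K(o,y)K(y,p)=(1+o(1))\sum_{w<y\le v}\omega'(v)e^{-(t_v-t_w)}\omega(w).
\end{equation}
A path from $p$ to $o$ is decreasing in $W$, so it has exactly one step $(v,w)$ with $w<y\le v$. Therefore
\begin{equation}\label{eq:cross}
K(o,p)=\one_{\{\tau(o,p)<\sqrt L\}}+\sum_{w<y\le v}\hat\delta_p(w,v)\,a(v,w)\,\hat\delta_o(v,w).
\end{equation}
For a step $(v,w)$ in this sum, \eqref{eq:in} and Lemma~\ref{lm:step}(c) give
\[ |\hat\delta_o(v,w)-\omega(w)|\lesssim L^{-1}\big(\epsilon_L+\one_{\{\tau(o,w)<\sqrt L\}}\big)K(w,o), \]
and similarly for $\hat\delta_p$. By \eqref{eq:tau} and $K(w,o)\le2K(y,o)$, these errors contribute $o(1)K(o,y)K(y,p)$ in total. So do the pairs in \eqref{eq:prod} that are not steps. The one exception is the term $\delta_p(v)\delta_o(w)$ when $\tau(o,p)<\sqrt L$, which is matched by the first term of \eqref{eq:cross}.
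\end{proof}

\begin{lemma}[Key estimate]\label{lm:key}
For large $L$ and $o\ne p$,
\[ \|\mu\|_p^2+\sum_{y\in W}g(y)^2\le C_L\big\{\|\mu\|_{o,p}^2+\ell_p(\mu)^2\big\}. \]
\end{lemma}

\begin{proof}
Write $\Delta:=\|\mu\|_{o,p}$, and let $|\cdot|$ be the norm of $\ell^2(W)$. The $\ell^2$-norm of $e$ is at most $C_L\Delta$. By \eqref{eq:in}, \eqref{eq:tau} and Schur's test, $|\bar g|\le C|g|+C\epsilon_L|\bar g|+C_L\Delta$. Hence $|\bar g|\le C|g|+C_L\Delta$.

Put $R:=g-I_g$. Each row of $E$ has $\ell^2$-norm $o(L^{-1/2})$, so \eqref{eq:Vol} gives
\[ |R|+\sqrt L\,|R(p)|\le o(1)|\bar g|+C_L\Delta. \]
By \eqref{eq:ode}, $I_g(y^+)=e^{-h_y}(1+2h_y)I_g(y)+2h_ye^{-h_y}R(y)$, and the first coefficient is at least $e^{h_y/2}$. Solving backwards from $p$, we find
\[ |I_g(y)|\le e^{-(t_p-t_y)/2}|I_g(p)|+\frac CL\sum_{w\ge y}e^{-(t_w-t_y)/2}|R(w)|. \]
Thus $|g|\le C\sqrt L|g(p)|+o(1)|\bar g|+C_L\Delta$. Every step starting at $p$ is $p$-outgoing, so $|g(p)-\ell_p(\mu)|\le C_L\Delta$. We conclude that $|\bar g|\le C_L(\Delta+|\ell_p(\mu)|)$. This bounds the $\ell^2$-norm of $\hat\mu$ on the $o$-incoming steps starting in $W$.

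Now let $(x,y)$ be $p$-outgoing and $o$-incoming. Its successors are $p$-outgoing. If one of them is $o$-incoming, then $\rho_y(x,o)>3\kappa$ by Lemma~\ref{lm:step}(a), and hence $y\in W$. Thus \eqref{eq:rec} expresses $\hat\mu(x,y)$ through quantities that are already bounded, each used at most $C_L$ times.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lin}]
Lemma~\ref{lm:key} shows that the norms $\|\cdot\|_o$ are finite and mutually equivalent. Let $V$ be the completion, $u_x:=\delta_x$, and $B(\mu',\mu):=\sum_x\mu'(x)\ell_x(\mu)$.

To see that $B$ is bounded, cut each path at the vertex $y$ where its $o$-incoming part ends and its $o$-outgoing part begins. The contribution of paths to $B(\mu',\mu)$ is then
\begin{align*}
&\sum_{y,w}\mu'(y)a(y,w)\hat\mu(y,w)+\sum_{x,y}\hat\mu'(y,x)a(x,y)\mu(y)\\
&\qquad+\frac2L\sum_{x,y,w}\hat\mu'(y,x)a(x,y)b(x,y,w)a(y,w)\hat\mu(y,w),
\end{align*}
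where $(x,y)$ is $o$-incoming and $(y,w)$ is $o$-outgoing. Since $(y,x)$ is $o$-outgoing by Lemma~\ref{lm:step}(b), this is at most $C_L\|\mu'\|_o\|\mu\|_o$. The remaining part of $K$ has finite range.

(i) is Lemma~\ref{lm:mult}.

(ii) Lemma~\ref{lm:mult} and the choice of $\kappa$ give
\begin{equation}\label{eq:four}
K(x,z)K(x',z')\le(1+\epsilon)\max\{K(x,x')K(z,z'),K(x,z')K(z,x')\},
\end{equation}
with $\epsilon=o(1)$. Summing over $x',z'$ gives the first inequality.

For the second, we may assume that $Y,Y'$ are finite positive combinations of the $u_x$, with $B(Y,Y)=B(Y',Y')=1$ and $B(Y,Y')\le1$. Put $Z:=Y+Y'$ and $f(x):=\sqrt{3/B(Z,Z)}\,\ell_x(Z)$. Then $K(x,z)\le f(x)f(z)$, and $Y,Y'$ are positive combinations of the vectors $u_x/f(x)$ with total mass at most $4$. Sample $k$ independent points from each combination. For an absolute constant $k$, some choice of samples changes each of the three values of $B$ by at most $10^{-3}$.

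It therefore suffices to consider a set of $2k$ points. Fix $x_0$ and put $D(x,z):=K(x,z)/\{K(x,x_0)K(z,x_0)\}$. By \eqref{eq:four}, $D(x,z)\le(1+\epsilon)\max\{D(x,w),D(w,z)\}$. Let $U(x,z)$ be the minimum, over chains from $x$ to $z$ in our set with at least one link, of the largest value of $D$ on a link. Then $U\le D\le(1+\epsilon)^{2k}U$. Each relation $\{U\le t\}$ is symmetric and transitive, so its indicator is positive semidefinite. Hence $U=\max U-\int_0^{\max U}\one_{\{U\le t\}}\,dt$ has at most one positive eigenvalue. It thus satisfies the reverse Cauchy--Schwarz inequality on nonnegative vectors. This proves (ii) for large $L$, which we now fix.

(iii) The first estimate follows from Lemma~\ref{lm:key}, because $\sum_{y\in W}(\ell_y(\mu)-g(y))^2\lesssim\|\mu\|_o^2$. In particular, $\|\ell_p\|_o\lesssim\|u_p\|_o\lesssim K(o,p)$.

For the second, let $\|Y\|_p\le1$ and $Y':=Y-\ell_o(Y)u_p/K(o,p)$. The coefficient of $u_p$ is bounded and $\ell_o(Y')=0$, so $\|Y'\|_o\lesssim1$. This gives $\|P\|_p\lesssim\|P\|_o+|P(u_p)|$.

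Next let $Y=\mu$ be supported in $W$, with $\sum\mu(y)^2\le1$, and define $Y'$ by the same formula. The coefficient of $u_p$ is again bounded, by the first estimate applied to $u_o$. After a step that is both $o$- and $p$-outgoing, every further vertex $w$ of a path has $\rho_w(o,p)\le2\epsilon_L$, so it is outside $W$. Hence $\|Y'\|_{o,p}\lesssim1$. Lemma~\ref{lm:key}, with $o$ and $p$ exchanged, gives $\|Y'\|_o\lesssim1$. Thus $|\sum\mu(y)P(u_y)|\lesssim\|P\|_o+|P(u_p)|$, which completes the proof.
\end{proof}

\section{The core and the dual body}\label{sc:core}

We record the following consequences of Proposition~\ref{pr:lin}(iii), which hold on both $V$ and $V^*$:
\begin{equation}\label{eq:basic}
\|u_p\|_o+\|\ell_p\|_o\lesssim K(o,p),\qquad\|\cdot\|_p\lesssim K(o,p)\|\cdot\|_o.
\end{equation}
Moreover, $\|Y\|_p\lesssim\|Y\|_o$ if $\ell_p(Y)=0$, and $\|P\|_p\lesssim\|P\|_o$ if $P(u_p)=0$.

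\begin{lemma}[Growth]\label{lm:grow}
Suppose that $\|Y\|_x\le A\ell_x(Y)$ and $\|Y\|_o\le2\|Y\|_x$ for all $x$. Then $\ell_p(Y)\ge c_AK(o,p)\|Y\|_o$ for all $p$. The same holds for $P\in V^*$, with $P(u_x)$ in place of $\ell_x(Y)$.
\end{lemma}

\begin{proof}
Let $\|Y\|_o=1$, so that $\ell_x(Y)\ge1/(2A)$ for all $x$. By Proposition~\ref{pr:lin}(iii), $\ell_y(Y)\to\infty$ as $d(o,y)\to\infty$, at a rate depending only on $A$. For $y\in W(o,p)$, the vector $Y':=Y-\ell_y(Y)u_o/K(o,y)$ satisfies $\ell_y(Y')=0$, so $\|Y'\|_y\lesssim1$. Hence $\ell_p(Y)\ge K(y,p)\{\ell_y(Y)/2-C\}$. If $p$ is far from $o$, take $y$ at a large fixed distance from $o$. For the remaining $p$ the claim is immediate. The dual proof is the same.
\end{proof}

The slice $\cK:=\cC\cap\{\ell_1=1\}$ is compact. Indeed, for $y\in W(1,z)$, the vector $u_z/K(1,z)-u_y/K(1,y)$ is annihilated by $\ell_1$, and its $\|\cdot\|_y$-norm is $O(1/K(1,y))$. The same bound then holds in $\|\cdot\|_1$. So the vectors $u_z/K(1,z)$ form a totally bounded set, whose closed convex hull is $\cK$.

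We call $\cZ:=\{Y\in\cC\mid B(Y,Y)=1\}$ the \emph{core}. It is path-connected, since $B\ge0$ on $\cC\times\cC$. For $Y\in\cZ$, we have $1\lesssim\|Y\|_x\lesssim\ell_x(Y)$ for all $x$. Lemma~\ref{lm:grow} gives a point $o$ with $B(Y',Y)\gtrsim\ell_o(Y')$ for all $Y'\in\cC$. Taking $Y'=Y$, we get $\ell_o(Y)\le C_1$ for a fixed constant $C_1$. Thus $\cZ$ is the union of the compact sets $\cZ_o:=\{Y\in\cZ\mid\ell_o(Y)\le C_1\}$. Put
\[ \cM_o(\ve):=\{Y\mid B(Y,Y)=1,\ \dist_o(Y,\cZ_o)<\ve\},\qquad\cM(\ve):=\bigcup_o\cM_o(\ve). \]
For small $\ve$, Proposition~\ref{pr:lin}(ii) and \eqref{eq:basic} give
\begin{equation}\label{eq:M}
\|Y\|_x\asymp\ell_x(Y)\asymp K(o,x)\qquad\text{for }Y\in\cM_o(\ve),\ x\in\Gamma.
\end{equation}
So $\cM=\cM(\ve)$ is a Hilbert manifold on which $\Gamma$ acts properly. On $\cM_o=\cM_o(\ve)$ we use the \emph{affine chart} $y=Y/\ell_o(Y)$, with the norm $\|\cdot\|_o$.

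Fix a large number $A$. For $P\in V^*$ and $\lambda>0$, put
\[ q_z(P,\lambda):=\frac{\|P\|_z^2+\lambda^2}{P(u_z)^2},\qquad\Phi(P,\lambda):=\sum_{z\in\Gamma}\varphi\big(q_z(P,\lambda)-A\big), \]
with $\Phi:=\infty$ if some $P(u_z)\le0$. This function is invariant and homogeneous of degree $0$. The \emph{dual body} $\cS:=\{\Phi\le1\}$ is closed in $V^*\times(0,\infty)$. By \eqref{eq:M} and \eqref{eq:basic}, for large $A$,
\begin{equation}\label{eq:zero}
\Phi(P,\lambda)=0\qquad\text{if }Y\in\cM_o\text{ and }\|P-B(Y,\cdot)\|_o+\lambda\le c.
\end{equation}

\begin{lemma}[Local structure of $\cS$]\label{lm:S}
Choose successively $A$ large, $m$ large and $\ve$ small. Let $(P,\lambda)\in\cS$, and choose $x$ with $\varrho:=\|P\|_x\le2\inf_z\|P\|_z$.
\begin{enumerate}[\rm(i)]
\item We have $\lambda\lesssim\varrho$. On the ball of radius $c\varrho$ about $(P,\lambda)$, for the norm $\|\cdot\|_x+|\cdot|$, the function $\Phi$ is smooth and $d^k\Phi=O(\varrho^{-k})$. Also $|\partial_\lambda\Phi|\lesssim\lambda\varrho^{-2}$ at $(P,\lambda)$.
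\item For $Y\in\cM_o$, we have $P(Y)\asymp\|P\|_o\asymp P(u_o)\asymp\varrho K(o,x)$.
\item If $\Phi(P,\lambda)=1$ and $Y\in\cM_o$, then $n:=-\partial_P\Phi\in V$ satisfies
\[ B(Y,n)\asymp K(o,x)/\varrho,\qquad0<B(n,n)\le1.04\,B(Y,n)^2. \]
Moreover, $\partial_P^2\Phi(\xi,\xi)\gtrsim\varrho^{-2}\dist_x(\xi,\R P)^2$ whenever $\xi(n)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $q_z\le A+1$, we have $\lambda\lesssim P(u_z)\asymp\|P\|_z$ for all $z$. In particular $x$ exists. Lemma~\ref{lm:grow} gives $P(u_z)\asymp\varrho K(x,z)$, and this persists on the ball. Proposition~\ref{pr:lin}(iii) then gives $q_z\le C_0+C_AK(x,z)^{-2}$ on the ball, with $C_0$ independent of $A$. For $A>C_0$, only points $z$ at bounded distance from $x$ contribute to $\Phi$. The estimates follow.

(ii) We have $P(u_z)\gtrsim\varrho\,\ell_x(u_z)$ for all $z$. Hence $P(Y)\gtrsim\varrho\,\ell_x(Y)\gtrsim\varrho K(o,x)\gtrsim\|P\|_o$ for $Y\in\cZ_o$. This persists on $\cM_o$ for small $\ve$. The other inequalities are immediate.

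(iii) Differentiation gives $n=\sum_zc_z(u_z+w_z)$, where $z$ is at bounded distance from $x$, $c_z\ge0$, $\sum c_z\asymp1/\varrho$, and $\|w_z\|_z\le A^{-1/2}$. Put $n':=\sum c_zu_z$, and take $Y'\in\cZ_o$ within $\ve$ of $Y$. By \eqref{eq:basic} and \eqref{eq:M}, the ratios $B(n,n)/B(n',n')$ and $B(Y,n)/B(Y',n')$ are $1+O(A^{-1/2}+\ve)$, with constants independent of $A$. Now apply Proposition~\ref{pr:lin}(ii).

Finally, apply Lemma~\ref{lm:conv} in $V^*\times\R$, on the hyperplane where $P(u_x)$ is constant, after rescaling by $\varrho$. Since $\Phi$ is homogeneous of degree $0$, its Hessian on $\ker d\Phi$ is unchanged by adding multiples of $(P,\lambda)$ to the argument. This proves the last claim.
\end{proof}

Fix $Y\in\cM_o$ and put $\nu:=B(Y,\cdot)$. By \eqref{eq:zero} and Lemma~\ref{lm:S}(iii), each line $t\mapsto(P+t\nu,\lambda)$ meets $\{\Phi=1\}$ exactly once, and transversally. Denote that value of $t$ by $j(P,\lambda)$. The function $j$ is smooth and homogeneous of degree $1$, and $j(P+t\nu,\lambda)=j(P,\lambda)-t$.

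\begin{lemma}[Graph estimates]\label{lm:j}
At points where $\|P+j(P,\lambda)\nu\|_o\asymp1$, we have, in the norm $\|\cdot\|_o$,
\[ dj=O(1),\qquad\partial_\lambda j=O(\lambda),\qquad d^kj=O(\lambda^{2-k})\quad(k\ge2), \]
and $\partial_P^2j(\xi,\xi)\gtrsim\dist_o(\xi,\R P+\R\nu)^2$.
\end{lemma}

\begin{proof}
We may assume $j(P,\lambda)=0$. In the notation of Lemma~\ref{lm:S}, $\varrho\asymp1/K(o,x)$, $\|\nu\|_x\lesssim1/\varrho$, and $-\partial_P\Phi(\nu)\asymp\varrho^{-2}$. This gives $\partial_\lambda j=O(\lambda)$.

Put $\pi\xi:=\xi-\xi(u_x)\nu/\nu(u_x)$. The coefficient of $\nu$ is $O(\|\xi\|_o)$. Since $\pi\xi$ vanishes at $u_x$, we have $\|\pi\xi\|_x\lesssim\|\xi\|_o$. Thus
\[ (\xi,t,l)\longmapsto\Phi(P+\varrho\,\pi\xi+\varrho^2t\nu,\lambda+\varrho l) \]
has bounded derivatives near the origin, and its $t$-derivative is bounded away from $0$. The implicit function theorem gives $dj=O(1)$ and $d^kj=O(\varrho^{2-k})$ for $k\ge2$. Recall that $\lambda\lesssim\varrho$.

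Put $\xi':=\xi+\partial_Pj(\xi)\nu$. Then
\[ \partial_P^2j(\xi,\xi)=-\partial_P^2\Phi(\xi',\xi')/\partial_P\Phi(\nu)\gtrsim\dist_x(\xi',\R P)^2. \]
For any $\xi''$, the functional $\xi''-\xi''(u_o)P/P(u_o)$ has $\|\cdot\|_x$-norm $O(\|\xi''\|_x)$ and vanishes at $u_o$. So its $\|\cdot\|_o$-norm is $O(\|\xi''\|_x)$ as well. Hence $\dist_x(\xi',\R P)\gtrsim\dist_o(\xi',\R P)$.
\end{proof}

\section{Negative curvature in infinite dimensions}\label{sc:inf}

For a curve in an affine chart with $\|\dot y\|=1$, we call the component of $\ddot y$ orthogonal to $\dot y$ its \emph{transverse acceleration}. For the geodesics of a Finsler metric, it is a function $\alpha(y,v)$ of the position and the unit direction.

\begin{theorem}[Infinite-dimensional model]\label{th:inf}
For every $\ve_1>0$, there is an invariant Finsler metric $F$ on $\cM$ with flag curvature at most $-1/10$, such that the following hold in the affine chart of $\cM_o$.
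\begin{enumerate}[\rm(i)]
\item On unit vectors, each derivative of $\sL$ is bounded, and $\sL_{vv}\ge c$.
\item $\|\alpha\|+\|d\alpha\|\le\ve_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the Hamiltonian.}
Identify covectors at $Y\in\cM_o$ with functionals $p\in V^*$ such that $p(Y)=0$, and let $\nu=B(Y,\cdot)$. For $p\ne0$ and small $\lambda$, define $H_\lambda(Y,p)>0$ by
\[ \Phi\big(\nu+p/H_\lambda(Y,p),\lambda\big)=1. \]
The ray $\nu+\R_+p$ starts in $\{\Phi=0\}$ by \eqref{eq:zero}, and it leaves $\cS$ by Lemma~\ref{lm:S}(ii). At any point $P$ of the ray where $\Phi=1$, Euler's identity and Lemma~\ref{lm:S} give
\[ \partial_P\Phi(P-\nu)=-\lambda\partial_\lambda\Phi-\partial_P\Phi(\nu)\ge(c-C\lambda^2)\varrho^{-2}>0. \]
So $H_\lambda$ is well defined, smooth, invariant and positively homogeneous, and $H_\lambda\asymp\|p\|_o$.

Take a smooth probability density $\chi_1$ supported in $[0,1]$, and put $\chi(t):=T^{-1}\chi_1(t/T)$. For $T$ large and then $s$ small, define
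\[ H:=\int\chi(t)H_{se^{-t}}\,dt. \]
We shall see that $H$ is the dual of the required metric. Below, $O_T(s)$ denotes a function each of whose derivatives, in the rescaled variables of Step~2, is bounded by $s$ times a constant depending on $T$ and on the order. All other constants are independent of $T$ and $s$.

\emph{Step 2: a normal form.}
Fix $Y_0\in\cM_o$ and $p_0$ with $H(Y_0,p_0)=1$. Put $\nu:=B(Y_0,\cdot)$ and $P_0:=\nu+p_0/H_s(Y_0,p_0)$, and let $j$ be the function associated with $Y_0$. Then $P_0(Y_0)=1$, $\|P_0\|_o\asymp1$ and $j(P_0,s)=0$.

The vector $n:=-\partial_Pj(P_0,s)$ is bounded and satisfies $\nu(n)=1$. Euler's identity gives $P_0(n)=s\,\partial_\lambda j=O(s^2)$. Put $n_0:=(n-P_0(n)Y_0)/(1-P_0(n))$. By Lemma~\ref{lm:S}(iii),
\[ P_0(n_0)=0,\qquad\nu(n_0)=1,\qquad\beta:=B(n_0,n_0)\text{ satisfies }\beta^2\le1.1. \]
For bounded $\xi\in V^*$ annihilating $Y_0$ and $n_0$, and for $t\in[-1,T+1]$, put
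\[ f(t,\xi):=s^{-2}j(P_0+s\xi,se^{-t}). \]
We have $f(0,0)=0$ and $f_\xi(0,0)=0$. By Lemma~\ref{lm:j}, $f$ and all its derivatives are bounded independently of $s$. Crucially, $c\le f_{\xi\xi}\le C$ also independently of $T$. Hence the average $\bar f(a,\xi):=\int\chi(t-a)f(t,\xi)\,dt$ satisfies
\begin{equation}\label{eq:slow}
c\le\bar f_{\xi\xi}\le C,\qquad\|\partial_a\bar f_{\xi\xi}\|+\|\partial_a^2\bar f_{\xi\xi}\|\le C/T.
\end{equation}

Near $Y_0$, use the projective chart $\{P_0=1\}$, written as
\[ y=Y_0+(\theta-1)n_0+s\omega,\qquad\omega\in\ker P_0\cap\ker\nu. \]
Put $\sigma(y):=-\frac12\log B(y,y)$, so that $Y=e^\sigma y$. In this chart, a covector is a functional $p$ with $p(y)=0$. Then $P:=p-d\sigma$ satisfies $P(y)=1$, and we parametrize it by
\[ P=\frac{P_0+s\xi+s^2\eta\nu}{1+s^2\{\xi(\omega)+\eta\theta\}}. \]
The rescaled variables are $(\theta,\omega,\xi,\eta)$. They range over a bounded set, with $\theta$ close to $1$.

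By the homogeneity of $\Phi$, the equation $H_\lambda=1+s^2\gamma$ is equivalent to
\[ j\big(P-s^2\gamma\,d\sigma,(1+s^2\gamma)e^\sigma\lambda\big)=0. \]
The coefficient of $\nu$ in $-d\sigma$ is $-\partial_\theta\sigma$, which is close to $1$. The other components of $s^2\gamma\,d\sigma$ change $\xi$ by $O_T(s)$ and the coefficient of $P_0$ by $O_T(s^2)$. For $\lambda=se^{-t}$, the equation therefore reads
\[ f(t-\sigma,\xi)-\eta+\gamma\,\partial_\theta\sigma+O_T(s)=0. \]
Solving for $\gamma$ and averaging over $t$, we see that $\{H=1\}$ is given by
\begin{equation}\label{eq:nf}
\eta=\bar f(-\sigma,\xi)+O_T(s).
\end{equation}
The point of \eqref{eq:nf} with $y=Y_0$ and $\xi=0$ lies on the ray of $p_0$, so it is $p_0$.

By \eqref{eq:slow} and \eqref{eq:nf}, for small $s$, the unit cospheres of $H$ are uniformly smooth and uniformly strongly convex, with constants depending on $T$ and $s$. So $H$ is dual to a Finsler metric $F$ satisfying (i).

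\emph{Step 3: curvature.}
We use $\sigma$ as a coordinate in place of $\theta$. Then $\theta=\theta_0(\sigma)+O_T(s)$, where
\begin{equation}\label{eq:theta}
e^{-2\sigma}=1+2(\theta_0-1)+\beta(\theta_0-1)^2,\qquad\theta_0'(0)=-1.
\end{equation}
On $\{H=1\}$, the canonical $1$-form is
\[ p\,dy=d\sigma+s^2\frac{\xi\,d\omega+\eta\,d\theta}{1+s^2\{\xi(\omega)+\eta\theta\}}=d\sigma+s^2(\tilde\xi\,d\omega-h\,d\sigma), \]
where $\tilde\xi=\xi+O_T(s)$ and $h=-\theta_0'(\sigma)\bar f(-\sigma,\tilde\xi)+O_T(s)$. Hence
\[ F=\dot\sigma\{1+s^2\mathcal L(\sigma,\omega,\dot\omega/\dot\sigma)\}, \]
where $\mathcal L$ is the Legendre transform of $h$ in $\tilde\xi$. The geodesics, parametrized by $\sigma$, are the trajectories of the Hamiltonian $h$. Along a unit speed geodesic, $\dot\sigma=1+O_T(s^2)$.

Every flag at our vector contains a vector $w$ in the $\omega$-direction. Substitute $\sL=\frac12\dot\sigma^2+s^2\dot\sigma^2\mathcal L+O_T(s^4)$ into \eqref{eq:R}. We find that $\cR(w,w)$ equals $s^2$ times the same expression for $\mathcal L$, up to $O_T(s^4)\|w\|^2$. The denominator of $\mathbf K$ is $s^2\mathcal L_{\dot\omega\dot\omega}(w,w)+O_T(s^4)\|w\|^2$.

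Up to $O_T(s)$, the Hamiltonian $h$ is independent of $\omega$. To the same accuracy, $\tilde\xi$ is constant along geodesics, and the coefficients of $\mathcal L$ in \eqref{eq:R} are
\[ \sbb=\scc=0,\qquad\sa=|\theta_0'|^{-1}\bar f_{\xi\xi}(-\sigma,\tilde\xi)^{-1}. \]
Thus \eqref{eq:R} and \eqref{eq:slow} give
\[ \mathbf K=-\frac{(|\theta_0'|^{-1/2})''}{|\theta_0'|^{-1/2}}\bigg|_{\sigma=0}+O(1/T)+O_T(s). \]
The first term is half the Schwarzian derivative of $\theta_0(\sigma)$. By \eqref{eq:theta}, the inverse function has $\sigma'=-1$, $\sigma''=2-\beta$ and $\sigma'''=6\beta-8$ at $\theta_0=1$. Its Schwarzian derivative is therefore $2-\frac32\beta^2$. Consequently
\[ \mathbf K=-1+\tfrac34\beta^2+O(1/T)+O_T(s)\le-\tfrac1{10} \]
for $T$ large and $s$ small.

\emph{Step 4: acceleration.}
Along a geodesic, Hamilton's equations give
\[ \frac{d\omega}{d\theta}=-\bar f_\xi+O_T(s),\qquad\frac{d^2\omega}{d\theta^2}=\frac{\partial_a\bar f_\xi}{\theta_0'}+O_T(s). \]
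Regard the second expression as a function of $(\theta,\omega,d\omega/d\theta)$. By \eqref{eq:slow}, its derivative in $d\omega/d\theta$ is $O(1/T)+O_T(s)$. Its derivative in $\omega$ is $O_T(s)$. Its value and its derivative in $\theta$ are bounded in terms of $T$.

In the unscaled coordinate $w=s\omega$, geodesics thus solve $w''=\alpha_0(\theta,w,w')$ with $\|\alpha_0\|+\|d\alpha_0\|\le C/T+C_Ts$. This chart is related to the affine chart of $\cM_o$ by a projective map, with bounds independent of $T$ and $s$. Projective maps act linearly on $\ddot y$ modulo $\dot y$. This proves (ii).
\end{proof}

\section{Thin convex domains}\label{sc:thin}

We now construct convex neighborhoods of the core that are very thin outside finitely many directions. By invariance, we work in the affine chart $y=Y/\ell_1(Y)$, with $\|\cdot\|=\|\cdot\|_1$. Given finite-dimensional subspaces $V_0\subset V_1\subset\cdots$ of $V$, let $Q_k$ be the orthogonal projection onto $V_k^\perp$. Put
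\[ |v|_n^2:=\|v\|^2+\sum_{k=1}^n4^k\|Q_kv\|^2,\qquad r:=2^{-n}, \]
so that $\|v\|\le|v|_n\le2\|v\|/r$.

\begin{proposition}[Thin domains]\label{pr:thin}
Let $\ve_1$ be small enough, and let $F$ be as in Theorem~\ref{th:inf}. There are subspaces $V_k$ and smooth invariant functions $f=f_n\ge0$ on $\cM$, vanishing near $\cZ$, such that $D_n:=\{f\le1\}\subset\cM(\ve/2)$. Each element of $\Gamma$ is bounded for $|\cdot|_n$ uniformly in $n$, and $|x^{-1}Y/\ell_x(Y)|_n\lesssim1$ for all $Y\in D_n$ and $x\in\Gamma$. On $D_n\cap\cM_1(\ve/2)$ the following hold, with constants independent of $n$.
\begin{enumerate}[\rm(i)]
\item $|df(v)|\lesssim|v|_n$ and $0\le d^2f(v,v)\lesssim|v|_n^2$.
\item If $f\ge1/2$ and $df(v)=0$, the geodesic $\gamma$ with $\dot\gamma(0)=v$ satisfies $(f\circ\gamma)''(0)\gtrsim|v|_n^2$.
\item If $f\ge1/2$, there is a tangent vector $e$ with $\|e\|\asymp r^2\|df\|$ and $df(e)\gtrsim\|df\|\|e\|$, such that $y-e$ lies in a compact set depending only on $n$.
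\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\ve'$ much smaller than $\ve$. Choose $V_0$ containing the Riesz vector of $\ell_1$, such that $\|Q_0y\|\le\ve'/2$ on $\cK$. Let $\psi_*\ge0$ be a smooth convex function on $V_0$ that is within $1/10$ of $\dist(\cdot,(1-Q_0)\cK)/\ve'$. Put
\[ \psi_n(y):=\psi_*(y-Q_0y)+\frac{\|Q_0y\|^2}{\ve'^2}+c\|y\|^2+\sum_{k=1}^n4^k\|Q_ky\|^2, \]
where $c\|y\|^2\le1/10$ on $\cK$. Define
\[ f(Y):=\sum_{p\in\Gamma}\varphi\big(\psi_n(p^{-1}Y/\ell_p(Y))-2\big). \]
The parameter $m$ of $\varphi$ is chosen afresh below.

The operators $T_pY:=p^{-1}(Y-\ell_p(Y)u_1/K(1,p))$ are uniformly bounded, by Proposition~\ref{pr:lin}(iii). By Theorem~\ref{th:inf}(ii), $\alpha$ is $C\ve_1$-Lipschitz over $\cM_1(\ve/2)$. Extend it to $V\times V$ by Kirszbraun's theorem. We choose $V_{k+1}$ inductively so that
\begin{enumerate}[(a)]
\item $\|Q_{k+1}y\|\le4^{-k-1}$ on $\cK$;
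\item $T_pV_k\subset V_{k+1}$ whenever $K(1,p)\le4^k$;
\item $\|Q_{k+1}\alpha(y,v)\|\le C\ve_1(\|Q_ky\|+\|Q_kv\|+4^{-k})$ over $\cM_1(\ve/2)$.
\end{enumerate}
Condition (c) can be met because the vectors $\alpha(y-Q_ky,v-Q_kv)$ lie in a compact set. Conditions (b) and (c) give
\begin{equation}\label{eq:wt}
|T_pY|_n\lesssim K(1,p)^{1/2}|Y|_n,\qquad|\alpha(y,v)|_n\lesssim\ve_1(|y|_n+|v|_n).
\end{equation}
For the first inequality, estimate the terms with $4^{k-1}<K(1,p)$ trivially and the others by (b). Together with (a), it shows that each $p$ is bounded for $|\cdot|_n$ uniformly in $n$. The constants in \eqref{eq:wt}, and in the rest of this proof, do not depend on $\ve_1$, on $F$, or on the choice of the $V_k$ with $k\ge1$.

By (a), $\psi_n\le1$ on $\cK$. For $Y\in\cM_1$,
\[ \frac{p^{-1}Y}{\ell_p(Y)}=\frac{u_{p^{-1}}}{K(1,p)}+\frac{T_pY}{\ell_p(Y)}. \]
The first term belongs to $\cK$, and the second has $|\cdot|_n$-norm $O(K(1,p)^{-1/2}|y|_n)$. So the sum defining $f$ is locally finite, and $f$ vanishes near $\cZ$. On $D_n$, every $\psi_n(p^{-1}Y/\ell_p(Y))$ is at most $3$, which gives the asserted bound in $|\cdot|_n$. Hence, on $D_n\cap\cM_1$, only $p$ in a fixed finite set contribute.

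Moreover, $\psi_n(y)\le3$ implies $\dist(y,\cK)\le6\ve'$. So $Y\in D_n\cap\cM_1$ is within $O(\ve')$ of a point of some $\cZ_o$, and $d(1,o)$ is bounded by \eqref{eq:M}. Thus $D_n\subset\cM(\ve/2)$ for small $\ve'$.

Since $d^2\psi_n\asymp|\cdot|_n^2$, Lemma~\ref{lm:conv} gives $d^2f(v,v)\ge cf|v|_n^2$ for a suitable fixed $m$. The upper bounds in (i) are immediate. In (ii), normalize $\|v\|=1$. By \eqref{eq:wt},
\[ (f\circ\gamma)''=d^2f(v,v)+df(\alpha)\ge c|v|_n^2-C\ve_1|v|_n, \]
which proves (ii) for small $\ve_1$.

For (iii), note that $\psi_n$ is the sum of $c_n\|y\|^2$, with $c_n\asymp r^{-2}$, and a smooth function of finitely many linear coordinates. Hence $df=c_nG_y(y,\cdot)+l_y$, where
\[ G_y:=2\sum_p\varphi'\big(\psi_n(p^{-1}y/\ell_p(y))-2\big)\,\ell_p(y)^{-2}\langle\cdot,\cdot\rangle_p, \]
and $l_y$ ranges over a bounded subset of a finite-dimensional space. For $1/2\le f\le1$, the forms $G_y$ range over a compact set of inner products uniformly equivalent to $\langle\cdot,\cdot\rangle$. Define $e\in\ker\ell_1$ by $c_nG_y(e,\cdot)=df$ on $\ker\ell_1$. The two estimates follow. The vector $y-u_1-e\in\ker\ell_1$ solves $G_y(y-u_1-e,\cdot)=-G_y(u_1,\cdot)-l_y/c_n$ on $\ker\ell_1$, so it lies in a compact set.
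\end{proof}

The next lemma will identify the fundamental group.

\begin{lemma}[No closed curves]\label{lm:closed}
If $\ve_1$ is small, there is no closed regular $C^2$-curve in $\cM(\ve/2)$ whose transverse acceleration is at most $2\ve_1$ in the affine chart of each $\cM_o(\ve/2)$.
\end{lemma}

\begin{proof}
Put $N_x(Y):=\ell_x(Y)-c\|Y\|_x^2/\ell_x(Y)$. For small $c$, \eqref{eq:M} gives $N_x\asymp\ell_x$ on $\cM$. Let $\Lambda$ be the maximum of $\ell_1(Y)/N_x(Y)$ over $x\in\Gamma$ and $Y$ on the curve. At a maximizing pair, $Y\in\cM_o(\ve/2)$ with $d(o,x)$ bounded, and $\|\ell_1\|_x\lesssim K(1,x)\asymp\Lambda$.

In the chart $\{\ell_x=1\}$, the function $\ell_1(y)/\Lambda-1+c\|y\|_x^2$ attains its maximum $0$ along the curve at this point. Its differential is bounded and annihilates the velocity. So its second derivative at unit speed is at least $2c-C\ve_1$. This is positive for small $\ve_1$, a contradiction.
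\end{proof}

\section{Reduction to finite dimensions}\label{sc:fin}

\begin{theorem}[Finsler realization]\label{th:main}
For every torsion-free hyperbolic group $\Gamma$, there is a compact connected smooth Finsler manifold $M$, with strictly convex boundary and negative flag curvature, such that $\pi_1(M)\cong\Gamma$.
\end{theorem}

\begin{proof}
The trivial group and $\mathbb Z$ are realized by a hyperbolic disk and a hyperbolic annulus. So we assume that $\Gamma$ is non-elementary. Fix $\ve_1$ and $F$ as in Section~\ref{sc:thin}.

\emph{Step 1: coordinates.}
The action on $\cM$ is proper, hence free. So $\cM/\Gamma$ is a separable metrizable smooth manifold modelled on an infinite-dimensional Hilbert space. By the theorem of Eells and Elworthy \cite{EE}, every such manifold is diffeomorphic to an open subset of $\ell^2$. Fix a diffeomorphism $\iota:\cM/\Gamma\to U\subset\ell^2$. Let $E_N\subset\ell^2$ be the span of the first $N$ basis vectors, and $\Pi_N$ the orthogonal projection onto it.

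Consider the points of the closure of $\cM_1(\ve/2)$ with $\sup_n|y|_n\le C$. They form a compact subset of $\cM_1$, and every neighborhood of it contains $D_n\cap\cM_1(\ve/2)$ for large $n$. On a fixed such neighborhood, the transition between the affine chart and $\iota$ has bounded derivatives up to order ten, as does its local inverse. Hence, in the coordinates $\iota$, the derivatives of $\sL$ used below are bounded on unit vectors, and $\sa\ge c$. For large $n$, the set $\iota(D_n/\Gamma)$ is closed and bounded in $\ell^2$, so $Z:=\iota(D_n/\Gamma)\cap E_N$ is compact.

From now on, all derivatives are taken in the coordinates $\iota$, at points represented in $D_n\cap\cM_1(\ve/2)$. For $F(v)=1$, put $[v]:=r|v|_n$, computed in the affine chart. Then $r\lesssim[v]\lesssim1$. Proposition~\ref{pr:thin}(i) gives
\begin{equation}\label{eq:df}
\begin{gathered}
\|df\|\lesssim r^{-1},\qquad\|d^2f\|\lesssim r^{-2},\\
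\|d^2f(v,\cdot)\|\lesssim r^{-2}[v],\qquad d^2f(w,w)\ge-Cr^{-1}\|w\|^2.
\end{gathered}
\end{equation}
We shall choose constants $\Lambda_1,\Lambda_2,\tau_0$, then $n$, then $N$, in this order. The constants $c,C$ and the symbols $\lesssim$ and $O(\cdot)$ are independent of all five. The symbol $O_*(\cdot)$ may depend on the first three.

\emph{Step 2: restriction to $E_N$.}
The second and third derivatives $\ddot y_N,\dddot y_N$ of a geodesic of $F|_{E_N}$ are given by the same formulas as $\ddot y,\dddot y$, with $\sa^{-1}$ replaced by $\sa_N^{-1}:=(\Pi_N\sa|_{E_N})^{-1}\Pi_N$. These formulas make sense for all $(y,v)$. They are Lipschitz uniformly in $N$. They converge pointwise to $\ddot y,\dddot y$, hence uniformly on compact sets.

In the affine chart, $(y,v)$ is within $C[v]$ of $(y-Q_ny,v-Q_nv)$, which lies in a compact set depending only on $n$. Since $[v]\gtrsim r$, we obtain, for $N$ large in terms of $n$,
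\begin{equation}\label{eq:Gal}
\|\ddot y_N-\ddot y\|+\|\dddot y_N-\dddot y\|\lesssim[v].
\end{equation}
(When $[v]$ is not small, this is trivial.)

Let $w\in E_N$ be $\sa$-orthogonal to $v\in E_N$, with $\langle\sa w,w\rangle=1$. Since $\sa_N^{-1}\le\sa^{-1}$, formulas \eqref{eq:R} and \eqref{eq:Gal} show that the curvature form of $F|_{E_N}$ satisfies
\begin{equation}\label{eq:Syn}
\cR_N(w,w)\le-\tfrac1{10}+C[v].
\end{equation}
This is a quantitative form of Synge's inequality.

\emph{Step 3: perturbation.}
In the Hilbert space $(V,|\cdot|_n)$, put
\[ z_o:=r\,\frac{o^{-1}Y}{\ell_o(Y)},\qquad\zeta_o:=dz_o(v),\qquad\Theta(z,\zeta):=\frac{|z|^2|\zeta|^2+\langle z,\zeta\rangle^2}{|\zeta|}. \]
The function $\Theta/2$ is the quadratic term in the expansion of the Klein metric at the origin. A direct calculation shows that $\Theta$ satisfies Hamel's equation, and that $\Theta_{zz}(\zeta,\zeta)=4|\zeta|^3$.

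Let $\chi_2\ge0$ be a smooth compactly supported function equal to $1$ on $\ell_1(\cM_1)$. Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define the invariant function
\[ F':=(1+\Lambda_1r^2f)F+\Lambda_2\sum_{o\in\Gamma}\chi_2(\ell_o(Y))\,\vartheta\Big(\frac{|\zeta_o|}{\tau_0F}\Big)\,\Theta(z_o,\zeta_o). \]
At our point, only $o$ in a fixed finite set contribute. For these $o$, the derivatives of $z_o$ are bounded uniformly in $n$, and $|z_o|\lesssim r$, $|\zeta_o|\lesssim[v]$. Also $|\zeta_1|=[v]$.

Put $G:=(F'^2-F^2)/2$. By \eqref{eq:df}, the quantities $G$, $G_y$ and $G_{yy}$, together with their $v$-derivatives, are $O_*(r^2)$, $O_*(r)$ and $O_*(1)$, respectively. So $F'$ is a Finsler metric near $Z$ for large $n$. By \eqref{eq:R}, the curvature form of $F'|_{E_N}$ is
\[ \cR'(w,w)=\cR_N(w,w)+\Delta+O_*(r), \]
where
\begin{equation}\label{eq:Del}
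\Delta:=-G_{yy}(w,w)+G_{vyy}(w;v,w)-\tfrac12G_{vvyy}(w,w;v,v)-\tfrac12\sL_{vvv}(w,w,X)
\end{equation}
and $X:=\sa_N^{-1}\{G_{yy}(v,\cdot)-G_{vyy}(\cdot\,;v,v)\}$. The arguments before a semicolon belong to the $v$-derivatives. The expression $\Delta$ is linear in $G_{yy}$, and its coefficients depend only on the Minkowski norm $F(y,\cdot)|_{E_N}$. Up to $O_*(r)$, $G_{yy}$ is the sum of the following terms.

The first is $2\Lambda_1r^2\sL\,d^2f$. In \eqref{eq:Del}, it gives $-\Lambda_1r^2d^2f(w,w)$ and terms containing $d^2f(v,\cdot)$. By \eqref{eq:df}, its contribution is at most $C\Lambda_1[v]$.

The others are $\Lambda_2\chi_2F\vartheta\,\Theta_{zz}(dz_o\,\cdot,dz_o\,\cdot)$, one for each $o$. Suppose first that $|\zeta_o|>2\tau_0$. Then the contribution to $\Delta$ is the curvature, at the origin $y'=0$, of the metric
\[ F(y,v)+\Lambda_2\chi_2\,\Theta\big(dz_o(y'),dz_o(v)\big)\qquad\text{on }E_N, \]
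where $y$, $\chi_2$ and $dz_o$ are frozen. This metric satisfies Hamel's equation in $(y',v)$. By \eqref{eq:proj}, the contribution is $-2\Lambda_2\chi_2|\zeta_o|^3$.

Suppose next that $|\zeta_o|\le2\tau_0$. Then $F\vartheta\Theta_{zz}$ and its first two $v$-derivatives are $O(\tau_0)$, $O(1)$ and $O(1/\tau_0)$. In \eqref{eq:Del}, each $v$-derivative comes with a factor $dz_o(v)=\zeta_o$. So the contribution is $O(\Lambda_2\tau_0)$.

Together with \eqref{eq:Syn}, this gives
\begin{equation}\label{eq:curv}
\cR'(w,w)\le-\tfrac1{10}+C(1+\Lambda_1)[v]-2\Lambda_2[v]^3+C\Lambda_2\tau_0+O_*(r).
\end{equation}

\emph{Step 4: the boundary.}
Suppose that $1/2\le f\le1$, and let $\|df\|_N$ be the norm of $df|_{E_N}$. We claim that
\begin{equation}\label{eq:dfN}
\|df\|_N\ge c\|df\|-1
\end{equation}
for $n$ large and $N$ large in terms of $n$. Let $e$ be as in Proposition~\ref{pr:thin}(iii), so that $\|e\|\lesssim r$. Then $d\iota(e)=\iota(y)-\iota(y-e)+O(\|e\|^2)$. The first term is in $E_N$, and the second lies in a compact set depending only on $n$. So $\dist(d\iota(e),E_N)\le C\|e\|^2+\epsilon_N$, where $\epsilon_N\to0$ as $N\to\infty$. Evaluating $df$ on $\Pi_Nd\iota(e)$ gives $\|df\|_N\ge c\|df\|-C\epsilon_Nr^{-2}$, which proves the claim.

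Let $v\in E_N$ satisfy $F(v)=1$ and $df(v)=0$, and let $\gamma$ be the geodesic of $F'|_{E_N}$ with initial velocity $v$. Then
\[ \ddot\gamma=\ddot y_N+\sa_N^{-1}(G_y-G_{vy}v)+O_*(r^2)=\ddot y_N+\Lambda_1r^2\sa_N^{-1}df+O_*(r[v]). \]
Here we used that the terms involving $\Theta$ contribute $O_*(|z_o||\zeta_o|+r^2)$. Combining this with Proposition~\ref{pr:thin}(ii), \eqref{eq:df}, \eqref{eq:Gal} and \eqref{eq:dfN}, we obtain
\begin{equation}\label{eq:bd}
(f\circ\gamma)''(0)\ge c\,r^{-2}[v]^2-C\|df\|[v]+c\Lambda_1r^2\|df\|^2-O_*([v]).
\end{equation}

We can now fix the constants.
\begin{itemize}
\item Choose $\Lambda_1$ so that the first three terms of \eqref{eq:bd} add up to at least $\frac c2r^{-2}[v]^2$.
\item Choose $\Lambda_2$ so that $C(1+\Lambda_1)t-2\Lambda_2t^3\le1/40$ for all $t\ge0$.
\item Choose $\tau_0$ so that $C\Lambda_2\tau_0\le1/40$.
\end{itemize}
For large $n$ and $N$, the right-hand side of \eqref{eq:curv} is negative. That of \eqref{eq:bd} is positive, because $[v]\gtrsim r$. By Sard's theorem, $f|_{U\cap E_N}$ has a regular value $t\in(1/2,1)$. Then $Z\cap\{f\le t\}$ is a compact manifold with strictly convex boundary and negative flag curvature.

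\emph{Step 5: the fundamental group.}
The function $f$ vanishes near the compact set $\iota(\cZ/\Gamma)$. For large $N$, the projection $\Pi_N$ maps this set into $Z\cap\{f=0\}$, and is homotopic in $U$ to the inclusion. Let $M$ be the component of $Z\cap\{f\le t\}$ containing the image. Since $\cZ$ is path-connected, the monodromy $\pi_1(M)\to\Gamma$ of the covering $\cM\to U$ is surjective.

Suppose that it has a nontrivial kernel. Take a shortest loop in the free homotopy class of a nontrivial element of the kernel. Since $\partial M$ is strictly convex, short minimal geodesics between nearby points of $M$ stay in $M$. So this loop is a closed geodesic of $F'|_{E_N}$, and it lifts to a closed curve $\gamma$ in $D_n$.

On a time interval of fixed length, $z_1\circ\gamma$ has norm $O(r)$ and bounded second derivative. Taylor's formula on an interval of length $\sqrt r$ gives $[\dot\gamma]\lesssim\sqrt r$. By invariance, this holds along all of $\gamma$. By \eqref{eq:Gal} and $G_y,G_{vy}=O_*(r)$, the acceleration of $\gamma$ differs from that of an $F$-geodesic by $O_*(\sqrt r)$. For large $n$, its transverse acceleration is thus at most $2\ve_1$. This contradicts Lemma~\ref{lm:closed}. Hence $\pi_1(M)\cong\Gamma$.
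\end{proof}

The groups constructed in \cite{OA1} and \cite{OA2} are torsion-free and hyperbolic, so we obtain the following.

\begin{corollary}
There is a compact Finsler manifold with strictly convex boundary and negative flag curvature whose fundamental group admits no proper cocompact isometric action on any proper $\CAT(0)$-space. There is also one whose fundamental group is not residually finite.
\end{corollary}

\begin{remark}[Barycenters]
The linear model gives an exact substitute for the barycenters studied in \cite{Oh}, and it does not require $\Gamma$ to be torsion-free. Let $\mu$ be a probability measure on $\Gamma$ with $\int K(1,z)\,\mu(dz)<\infty$. Normalizing $\int u_z\,\mu(dz)$ gives a point of $\cZ$ that depends equivariantly on $\mu$. For independent samples $Z_i$ with law $\mu$, the normalizations of $u_{Z_1}+\dots+u_{Z_k}$ are inductive means along projective segments. They converge to this point almost surely, by the law of large numbers in $V$. If $\int K(1,z)^2\,\mu(dz)<\infty$, they also satisfy a central limit theorem. This center is in general different from the minimizer of the mean squared distance.
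\end{remark}

\begin{remark}[Further problems]
\begin{enumerate}[(a)]
\item Can the metric in Theorem~\ref{th:main} be made reversible? Our averaging relies on the near conservation of the momentum $\tilde\xi$, and this is lost if $F$ is replaced by $F(v)+F(-v)$.
\item Torsion-freeness is used only in Section~\ref{sc:fin}. An equivariant replacement for the theorem of Eells and Elworthy should lead to an orbifold version for all hyperbolic groups.
\item Negative flag curvature does not by itself make the distance function convex. It remains to be seen whether $M$ can be chosen so that squared distance functions on its universal cover are uniformly convex.
\end{enumerate}
\end{remark}

\end{document}
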